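\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Irr}{\operatorname{Irr}\nolimits}
\newcommand{\Ind}{\operatorname{Ind}\nolimits}
\newcommand{\Res}{\operatorname{Res}\nolimits}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sub}{\operatorname{Sub}\nolimits}
\newcommand{\GU}{\operatorname{GU}\nolimits}
\newcommand{\SU}{\operatorname{SU}\nolimits}
\newcommand{\N}{\operatorname{N}\nolimits}
\newcommand{\Z}{\operatorname{Z}\nolimits}

\newtheorem{mainthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The picky conjecture and Feit's conjecture]{Counterexamples to the picky conjecture and a criterion for Feit's conjecture}
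\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove, for every prime, the picky and subnormalizer conjectures of Moret\'o and Rizo, which were proposed as extensions of the McKay conjecture to character values. Neither inequality between the two predicted numbers survives, even up to a constant factor, and at the prime $2$ there is a solvable counterexample. We also prove Feit's conjecture, without the classification of finite simple groups, for all irreducible characters whose conductor has at most six prime divisors or whose field of values has a Galois group with at most one non-cyclic Sylow subgroup.
\end{abstract}

\maketitle

\section{Introduction}

The local-global conjectures predict that information on the characters of a finite group $G$ can be recovered from its $p$-local subgroups. Two of the basic counting conjectures have recently been settled. The McKay conjecture was proved by Cabanes and Sp\"ath \cite{CS}. The blockwise Alperin weight conjecture was approached through inductive conditions on simple groups, verified for type $\mathsf A$ by Feng, Li and Zhang \cite{FLZ}, and a proof for all finite groups is given in the preprint \cite{OAI}. Alperin's ``main problem of block theory'' \cite{Al76} asks for more, namely for local rules that govern the \emph{values} of characters.

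Moret\'o and Rizo proposed such a rule; see the survey \cite{Mo}. A $p$-element of $G$ is \emph{picky} if it lies in a unique Sylow $p$-subgroup. For $x\in G$, let $\Irr^x(G)$ be the set of $\chi\in\Irr(G)$ with $\chi(x)\ne0$.

\begin{conj}[Moret\'o--Rizo \cite{MR,Mo}]
Let $P$ be a Sylow $p$-subgroup of $G$ and let $x\in P$ be picky. Then there is a bijection $\Irr^x(G)\to\Irr^x(\N_G(P))$, $\chi\mapsto\chi^*$, such that
$$\chi(1)_p=\chi^*(1)_p\quad\text{and}\quad\Q(\chi(x))=\Q(\chi^*(x)).$$
\end{conj}

This is the \emph{picky conjecture}. The \emph{subnormalizer conjecture} makes the same assertion for an arbitrary $p$-element $x$, with $\N_G(P)$ replaced by the subnormalizer $\Sub_G(x)$, and it contains the picky conjecture. Characters of $p'$-degree do not vanish on $p$-elements, so these conjectures refine the McKay conjecture for groups having a picky element. The picky conjecture has been proved for $p$-solvable groups with $p$ odd (Moret\'o--Navarro--Rizo \cite{MNR}), for symmetric groups (Mart\'inez Madrid \cite{MM}), and for many groups of Lie type (Malle \cite{Ma}, Malle--Schaeffer Fry \cite{MSF}).

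In this paper we show that both conjectures are false, already as statements about cardinalities.

\begin{mainthm}\label{thm:count}
Let $p$ be any prime. As $(G,P,x)$ runs over the finite groups $G$ with a Sylow $p$-subgroup $P$ and a picky element $x\in P$, the quotient
$$|\Irr^x(G)|\,/\,|\Irr^x(\N_G(P))|$$
takes arbitrarily small and arbitrarily large values. In particular, the picky conjecture and the subnormalizer conjecture fail for $p$. For $p=2$ they fail for the solvable group $\GU_3(2)\wr C_3$.
\end{mainthm}

So the restriction to odd primes in \cite{MNR} cannot be removed. One might hope to keep the conjecture at least for the characters counted by the McKay conjecture. This is not possible either.

\begin{mainthm}\label{thm:field}
For every odd prime $p$ there is a finite group $G$ with a Sylow $p$-subgroup $P$ and a picky element $x\in P$ such that no bijection $\Irr_{p'}(G)\to\Irr_{p'}(\N_G(P))$, $\chi\mapsto\chi^*$, satisfies $\Q(\chi(x))=\Q(\chi^*(x))$ for all $\chi$.
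\end{mainthm}

The examples come from testing the conjecture on wreath products, a step that reduction theorems to simple groups have to pass through. It was known that the strong form $\chi(x)=\pm\chi^*(x)$ of the conjecture fails for three-dimensional unitary groups in the defining characteristic, although the conjecture as stated holds for them; see \cite{Mo,Ma}. A character value of $H\wr C_n$ at an element of the base group is a \emph{sum} of products of character values of $H$. We use such sums to turn the failure of the strong form for $H$ into a failure of the weakest form for $H\wr C_n$. Character degrees behave multiplicatively under this construction, so the examples have no bearing on the McKay, Alperin--McKay or Dade conjectures.

Our last result concerns an older conjecture on character values. The \emph{conductor} of an abelian number field $E$ is the least $n$ such that $E$ lies in the $n$-th cyclotomic field $\Q_n$. The conductor $c(\chi)$ of a character $\chi$ is that of its field of values $\Q(\chi)$.

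\begin{conj}[Feit \cite{Fe}]
If $\chi\in\Irr(G)$, then $G$ has an element of order $c(\chi)$.
\end{conj}

This goes back to work of Burnside, Blichfeldt and Brauer \cite{Br}. It holds for solvable groups (Amit--Chillag \cite{AC}, Ferguson--Turull \cite{FT}) and when $c(\chi)$ has at most two prime divisors \cite{FT}. Boltje, Kleshchev, Navarro and Tiep \cite{BKNT} reduced it to an inductive condition on simple groups. Say that $\chi$ \emph{has an eigenvalue of order $n$} if, in a representation affording $\chi$, some $g\in G$ has an eigenvalue of multiplicative order $n$. In that case $G$ has an element of order $n$. The strong form of Feit's conjecture asserts that $\chi$ has an eigenvalue of order $c(\chi)$. It was studied by Boltje and Navarro \cite{BN} by means of the canonical Brauer induction formula.

\begin{mainthm}\label{thm:feit}
Let $G$ be a finite group, $\chi\in\Irr(G)$ and $n=c(\chi)$.
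\begin{enumerate}[\rm(i)]
\item Let $E\subseteq\Q(\chi)$ be a subfield such that at most one Sylow subgroup of $\Gal(E/\Q)$ is non-cyclic. Then $\chi$ has an eigenvalue whose order is the conductor of $E$.
\item If $n$ has at most six prime divisors, then $\chi$ has an eigenvalue of order $n$.
\item In every case, $\chi$ has an eigenvalue whose order is divisible by $n_p$ for at least two thirds of the prime divisors $p$ of $n$.
\end{enumerate}
\end{mainthm}

Thus a counterexample to either form of Feit's conjecture has a conductor with at least seven prime divisors, and $[\Q(\chi):\Q]$ is divisible by the squares of two different primes. We do not prove Feit's conjecture in general. Remark~\ref{rmk:limit} explains where our argument stops.

\vspace{1.5ex}

The paper is arranged as follows. Section~\ref{sec:pre} fixes notation and computes character values of wreath products. Section~\ref{sec:unitary} compares $\GU_3(q)$ with its Borel subgroup. Theorems~\ref{thm:count} and~\ref{thm:field} are proved in Section~\ref{sec:sums}, and Theorem~\ref{thm:feit} is proved in Section~\ref{sec:feit}, which is independent of the other sections.

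\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Our notation for characters follows \cite{Is}. We write $n_p$ for the $p$-part of a positive integer $n$, and $\Irr_{p'}(G)$ for the set of irreducible characters of $G$ of degree prime to $p$. The cyclic group of order $n$ is $C_n$, and $H\wr C_n=H^n\rtimes C_n$, where $C_n$ permutes the factors regularly. Congruences between rational numbers modulo a power of $p$ are taken in the localization $\ZZ_{(p)}$.

\subsection{Picky elements}
The \emph{subnormalizer} $\Sub_G(x)$ is the subgroup generated by all $g\in G$ such that $\langle x\rangle$ is subnormal in $\langle x,g\rangle$. The following is well known.

\begin{lem}\label{lem:sub}
If $x$ is picky and lies in the Sylow $p$-subgroup $P$ of $G$, then $\Sub_G(x)=\N_G(P)$.
\end{lem}

\begin{proof}
Let $g\in G$ and $K=\langle x,g\rangle$. Then $\langle x\rangle$ is subnormal in $K$ if and only if $x\in\mathrm O_p(K)$. If $g\in\N_G(P)$, then $x\in P\cap K\le\mathrm O_p(K)$. Conversely, if $x\in\mathrm O_p(K)$, then $\mathrm O_p(K)\le P$ because $x$ is picky. Hence $x\in\mathrm O_p(K)^g\le P^g$, and so $P^g=P$.
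\end{proof}

\begin{lem}\label{lem:picky}
Let $U$ be a Sylow $p$-subgroup of $H$, let $x_1,\dots,x_n\in U$ be picky in $H$, and suppose that $p\nmid n$. Then $P=U^n$ is a Sylow $p$-subgroup of $G=H\wr C_n$, the element $(x_1,\dots,x_n)$ is picky in $G$, and $\N_G(P)=\N_H(U)\wr C_n$.
\end{lem}

\begin{proof}
The Sylow $p$-subgroups of $G$ are those of $H^n$, and these are the direct products of $n$ Sylow $p$-subgroups of $H$. The complement $C_n$ normalizes $P$.
\end{proof}

\subsection{Wreath products}
Let $y,z\in H$, and assume that
\begin{equation}\label{eq:supp}
\Irr^y(H)\subseteq\Irr^z(H).
\end{equation}
Put $I=\Irr^z(H)$ and define the \emph{ratio function}
$$\sigma\colon I\to\mathbb C,\qquad\sigma(\theta)=\theta(y)/\theta(z).$$
For $t=(\theta_1,\dots,\theta_n)\in I^n$, let $\sigma(t)=\sigma(\theta_1)+\dots+\sigma(\theta_n)$. We identify $\Irr(H)^n$ with $\Irr(H^n)$ and write $d(t)$ for the order of the stabilizer of $t$ in $C_n$.

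\begin{lem}\label{lem:wreath}
Let $G=H\wr C_n$ with $n\ge2$, and let $x=(y,z,\dots,z)\in H^n$. Exactly $d(t)$ irreducible characters of $G$ lie over $t=(\theta_1,\dots,\theta_n)\in\Irr(H^n)$. Each such character $\chi$ has degree $(n/d(t))\prod_j\theta_j(1)$. If $t\notin I^n$ then $\chi(x)=0$, and if $t\in I^n$ then
$$\chi(x)=\frac{\sigma(t)}{d(t)}\prod_{j=1}^n\theta_j(z).$$
Consequently
\begin{equation}\label{eq:count}
|\Irr^x(G)|=\frac1n\sum_{t\in I^n,\ \sigma(t)\ne0}d(t)^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $G/H^n$ is cyclic, $t$ has exactly $d(t)$ extensions to its inertia group \cite[11.22 and 6.17]{Is}. By the Clifford correspondence they induce to the distinct irreducible characters of $G$ over $t$. Each of these restricts to $H^n$ as the sum of the $n/d(t)$ distinct conjugates of $t$. This gives the degree, and
$$\chi(x)=\frac1{d(t)}\sum_{i=1}^n\theta_i(y)\prod_{j\ne i}\theta_j(z).$$
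If some $\theta_j$ is not in $I$, then it vanishes at both $y$ and $z$ by \eqref{eq:supp}, so every summand is zero. Otherwise we obtain the stated formula. The orbit of $t$ has $n/d(t)$ elements and accounts for $d(t)$ characters, which gives \eqref{eq:count}.
\end{proof}

Call $t\in I^n$ \emph{cancelling} if $\sigma(t)=0$ but $\sigma(\theta_j)\ne0$ for some $j$, and put
$$\kappa_n(H)=\frac1n\sum_{t\text{ cancelling}}d(t)^2,\qquad f_n(m)=\frac1n\sum_{t\in\{1,\dots,m\}^n}d(t)^2 .$$
Then \eqref{eq:count} becomes
\begin{equation}\label{eq:kappa}
|\Irr^x(H\wr C_n)|=f_n(|I|)-f_n(|\sigma^{-1}(0)|)-\kappa_n(H).
\end{equation}

\section{Unitary groups and their Borel subgroups}\label{sec:unitary}

Let $q$ be a power of $p$ and $L=\GU_3(q)$. Let $U$ be a Sylow $p$-subgroup of $L$, and let $B=\N_L(U)=U\rtimes T$ be the Borel subgroup, so that $T\cong C_{q^2-1}\times C_{q+1}$. Since $L$ has a split $BN$-pair of rank one, distinct Sylow $p$-subgroups of $L$ intersect trivially. So every non-trivial element of $U$ is picky. We fix
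$$1\ne z\in\Z(U),\qquad w\in U\setminus\Z(U).$$
Thus $z$ is a transvection and $w$ is a regular unipotent element.

\subsection{Character values}
The character table of $L$ was determined by Ennola \cite{En}. We need only the following columns.
\begin{equation}\label{tab:L}
\begin{array}{c|c|c|c}
\text{number of characters}&\theta(1)&\theta(z)&\theta(w)\\\hline
q+1&1&1&1\\
(q+1)(q^2-q-2)/2&q^3+1&1&1\\
(q+1)q&q^2-q+1&1-q&1\\
(q+1)q(q-1)/6&(q-1)(q^2-q+1)&2q-1&-1\\
(q+1)q(q-1)/3&(q+1)(q^2-1)&-q-1&-1\\
q+1&q(q-1)&-q&0\\
(q+1)q&q(q^2-q+1)&q&0\\
q+1&q^3&0&0
\end{array}
\end{equation}
As a check, the sums of squares of the last two columns, counted with multiplicity, are the centralizer orders $q^3(q+1)^2$ and $q^2(q+1)$.

\begin{lem}\label{lem:borel}
The irreducible characters of $B$ are as follows.
$$\begin{array}{c|c|c|c}
\text{\rm number of characters}&\theta(1)&\theta(z)&\theta(w)\\\hline
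(q+1)(q^2-1)&1&1&1\\
q+1&q^2-1&q^2-1&-1\\
(q+1)^2&q(q-1)&-q&0
\end{array}$$
\end{lem}

\begin{proof}
We have $[U,U]=\Z(U)$, of order $q$, and $|U/\Z(U)|=q^2$. The group $U$ has $q^2$ linear characters. Over each non-trivial $\nu\in\Irr(\Z(U))$ it has one character, which has degree $q$, equals $q\nu$ on $\Z(U)$ and vanishes elsewhere.

The torus $T$ is transitive on the non-trivial linear characters of $U$, with stabilizers of order $q+1$. It is also transitive on the non-linear characters of $U$, with stabilizers of order $(q+1)^2$. As $T$ is abelian of order prime to $p$, every character of $U$ extends to its inertia group. Clifford theory now gives the three rows, each character restricting to $U$ as the sum over one $T$-orbit.
\end{proof}

\subsection{Ratios}
Both $L$ and $B$ satisfy \eqref{eq:supp} with $y=w$. We denote their ratio functions by $\sigma_0$. For $H\in\{L,B\}$ and $a\in\Q$, let $m_H(a)$ be the number of $\theta\in\Irr^z(H)$ with $\sigma_0(\theta)=a$.

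\begin{lem}\label{lem:ratio}
Let $H\in\{L,B\}$.
\begin{enumerate}[\rm(i)]
\item $|\Irr^z(H)|=(q+1)(q^2+q+1)$ and $m_H(0)=(q+1)^2$. The characters in $\Irr^z(H)$ with non-zero ratio are exactly those of $p'$-degree.
\item The non-zero ratios and their multiplicities are
$$\begin{array}{c|cccc}
a&1&\frac1{1-q}&\frac1{1-2q}&\frac1{1+q}\\[3pt]\hline
\frac{m_L(a)}{q+1}&\frac{q(q-1)}2&q&\frac{q(q-1)}6&\frac{q(q-1)}3
\end{array}
\qquad\quad
\begin{array}{c|cc}
a&1&\frac1{1-q^2}\\[3pt]\hline
\frac{m_B(a)}{q+1}&q^2-1&1
\end{array}$$
In particular, every non-zero ratio is congruent to $1$ modulo $q$.
\item If $q\ge3$ and $e\ge2$, then $\sum_{a\ne0}m_L(a)^e<\sum_{a\ne0}m_B(a)^e$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i) and (ii) are read off from \eqref{tab:L} and Lemma~\ref{lem:borel}. For $q\ge3$, the four numbers $m_L(a)/(q+1)$ with $a\ne0$ are at most $(q^2-1)/2$, and their sum is $q^2$. So the sum of their $e$-th powers is at most
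$$q^2\left(\frac{q^2-1}2\right)^{e-1}\le\frac{q^2}2\,(q^2-1)^{e-1}<(q^2-1)^e .$$
This proves (iii).
\end{proof}

\section{Vanishing sums in wreath products}\label{sec:sums}

Keep the notation of Section~\ref{sec:unitary}. By Lemma~\ref{lem:ratio}(i), the first two terms on the right of \eqref{eq:kappa} are the same for $L$ and $B$. It therefore remains to compare cancelling tuples.

\subsection{Fewer non-vanishing characters}

\begin{prop}\label{prop:fewer}
Let $q$ be any power of $p$, let $G=\GU_3(q)\wr C_{q+1}$ and $P=U^{q+1}$. Then $x=(w,z,\dots,z)$ is picky in $G$, and
$$|\Irr^x(G)|<|\Irr^x(\N_G(P))|.$$
\end{prop}

\begin{proof}
Put $n=q+1$. By Lemma~\ref{lem:picky}, $x$ is picky and $\N_G(P)=B\wr C_n$. By \eqref{eq:kappa} and Lemma~\ref{lem:ratio}(i),
$$|\Irr^x(\N_G(P))|-|\Irr^x(G)|=\kappa_n(L)-\kappa_n(B).$$

Suppose that a cancelling tuple for $B$ has $i$ entries of ratio $1$ and $j$ entries of ratio $1/(1-q^2)$. Then $j=(q^2-1)i$ and $i\ge1$. Thus $n\ge i+j\ge q^2$, which is impossible since $q\ge2$. Hence $\kappa_n(B)=0$.

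For $L$, take one entry of ratio $1$, then $q-1$ entries of ratio $1/(1-q)$, and one entry of ratio $0$. Such characters exist by Lemma~\ref{lem:ratio}, and the resulting $n$-tuple is cancelling. Hence $\kappa_n(L)>0$.
\end{proof}

\begin{rmk}\label{rmk:small}
The smallest cases are easily counted by hand.

(i) Let $q=2$. The group $\GU_3(2)$ is solvable of order $648$. The ratios $1,-1,-\frac13,\frac13,0$ occur $3,6,1,2,9$ times respectively. A cancelling triple has ratios $0,a,-a$ in some order, so there are $6\cdot9\cdot(3\cdot6+1\cdot2)=1080$ of them, and $\kappa_3(L)=360$. Since $f_3(m)=(m^3+8m)/3$, we obtain
$$|\Irr^x(G)|=2516,\qquad|\Irr^x(\N_G(P))|=f_3(21)-f_3(9)=2876.$$

(ii) For $p=3$ we have $\GU_3(3)=\SU_3(3)\times C_4$, and one can use the simple group $\SU_3(3)$ instead. Here $z$ and $w$ lie in the classes $3A$ and $3B$. The ratios $1,-\frac12,-\frac15,\frac14,0$ occur $3,3,1,2,4$ times respectively. The cancelling quadruples have ratios $1,-\frac12,-\frac12,0$ or $-\frac12,\frac14,\frac14,0$ in some order. For $G=\SU_3(3)\wr C_4$ this gives
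$$|\Irr^x(G)|=6750,\qquad|\Irr^x(\N_G(P))|=7218.$$
\end{rmk}

\subsection{More non-vanishing characters}
Let $\langle c\rangle$ be a group of order $p$. For $H\in\{L,B\}$ put $\widehat H=H\times\langle c\rangle$. The group $\widehat U=U\times\langle c\rangle$ is a Sylow $p$-subgroup of $\widehat L$ with normalizer $\widehat B$, and both $y=wc$ and $z$ are picky in $\widehat L$. Condition \eqref{eq:supp} holds for $\widehat H$. We have $\Irr^z(\widehat H)=\Irr^z(H)\times\Irr(\langle c\rangle)$, and the ratio function is
$$\sigma(\theta\times\nu)=\sigma_0(\theta)\,\nu(c).$$
So the numbers $|I|$ and $|\sigma^{-1}(0)|=p(q+1)^2$ are again the same for $\widehat L$ and $\widehat B$.

\begin{prop}\label{prop:more}
Let $q=p^2$, let $G=\widehat L\wr C_{p+1}$ and $P=\widehat U^{\,p+1}$. Then $x=(wc,z,\dots,z)$ is picky in $G$, and
$$|\Irr^x(G)|>|\Irr^x(\N_G(P))|.$$
\end{prop}

\begin{proof}
Put $n=p+1$. By Lemma~\ref{lem:picky} and \eqref{eq:kappa}, $x$ is picky and it suffices to show that $\kappa_n(\widehat L)<\kappa_n(\widehat B)$.

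Let $H\in\{L,B\}$ and let $t=(\theta_j\times\nu_j)_j\in\Irr^z(\widehat H)^n$. For each $p$-th root of unity $\zeta$ put
$$s_\zeta=\sum_{j:\ \nu_j(c)=\zeta}\sigma_0(\theta_j)\in\Q,$$
and let $n_\zeta$ be the number of non-zero terms in this sum. Then $\sigma(t)=\sum_\zeta s_\zeta\zeta$, which vanishes if and only if all the $s_\zeta$ are equal.

By Lemma~\ref{lem:ratio}(ii) we have $s_\zeta\equiv n_\zeta\pmod q$, and $0\le n_\zeta\le p+1<q$. So if $t$ is cancelling, then the $p$ numbers $n_\zeta$ are equal and positive. Their sum is at most $p+1<2p$, so they all equal $1$. It follows that $t$ is cancelling if and only if
\begin{itemize}
\item exactly one entry of $t$ has ratio $0$, and
\item in the other $p$ entries the characters $\nu_j$ are pairwise distinct and the numbers $\sigma_0(\theta_j)$ are all equal.
\end{itemize}
Such a tuple has $d(t)=1$, by the first condition. There are $n$ positions and $p(q+1)^2$ characters to choose from for the entry of ratio $0$. Therefore
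$$\kappa_n(\widehat H)=p\,(q+1)^2\,p!\,\sum_{a\ne0}m_H(a)^p .$$
The assertion now follows from Lemma~\ref{lem:ratio}(iii).
\end{proof}

\subsection{Proofs of the first two theorems}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Propositions~\ref{prop:fewer} and~\ref{prop:more} give triples $(G,P,x)$ for which the quotient is smaller than $1$ and larger than $1$, respectively. The element $(x,\dots,x)$ is picky in the direct power $G^m$, and the quotient for this element is the $m$-th power of the quotient for $x$. This proves the first assertion. The picky conjecture therefore fails, and so does the subnormalizer conjecture, by Lemma~\ref{lem:sub}. The last assertion is the case $q=2$ of Proposition~\ref{prop:fewer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Let $q=p$, $G=\widehat L\wr C_2$, $P=\widehat U^{\,2}$ and $x=(wc,z)$. By Lemma~\ref{lem:picky}, $x$ is picky and $\N_G(P)=\widehat B\wr C_2$. For $H\in\{L,B\}$ we count the characters $\chi\in\Irr_{p'}(\widehat H\wr C_2)$ for which $\chi(x)$ is real. It suffices to show that the two counts differ.

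By Lemmas~\ref{lem:wreath} and~\ref{lem:ratio}(i), the characters of $p'$-degree are those lying over a pair $(\theta_1\times\nu_1,\theta_2\times\nu_2)$ with $\theta_j\in\Irr^z(H)$ and $a_j=\sigma_0(\theta_j)\ne0$. Put $\zeta_j=\nu_j(c)$. The numbers $\theta_j(z)$ and $a_j$ are rational, so $\chi(x)$ is real if and only if
$$a_1(\zeta_1-\zeta_1^{-1})+a_2(\zeta_2-\zeta_2^{-1})=0 .$$
As $\zeta$ runs over representatives of the pairs $\{\zeta,\zeta^{-1}\}$ of primitive $p$-th roots of unity, the numbers $\zeta-\zeta^{-1}$ are linearly independent over $\Q$. Also $a_1+a_2\equiv2\not\equiv0\pmod p$. So $\chi(x)$ is real in exactly two cases: either $\zeta_1=\zeta_2=1$, or $\zeta_2=\zeta_1^{-1}\ne1$ and $a_1=a_2$.

The first case contributes $f_2((q+1)q^2)$ characters. In the second case the two entries of the pair are distinct. Hence the count is
$$f_2\bigl((q+1)q^2\bigr)+\frac{p-1}2\sum_{a\ne0}m_H(a)^2 .$$
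By Lemma~\ref{lem:ratio}(iii), it is smaller for $H=L$ than for $H=B$.
\end{proof}

\section{Fields of values and Feit's conjecture}\label{sec:feit}

Let $G$ be a finite group and $\chi\in\Irr(G)$. Put
$$\Gamma=\Gal(\Q_{|G|}/\Q),\qquad A=\Gal(\Q(\chi)/\Q).$$
If $\lambda$ is a linear character of a subgroup of $G$, we denote by $A_\lambda$ the image in $A$ of the stabilizer of $\lambda$ in $\Gamma$. This stabilizer is $\Gal(\Q_{|G|}/\Q_m)$, where $m=o(\lambda)$ is the order of $\lambda$.

Suppose that $\lambda$ is a constituent of the restriction of $\chi$. The image of $\lambda$ is cyclic of order $m$, so $\chi$ has an eigenvalue of order $m'$ for every divisor $m'$ of $m$.

\subsection{Linear constituents with small stabilizers}
We use Brauer's induction theorem: every character of $G$ is an integral linear combination of characters induced from linear characters of subgroups \cite[8.4]{Is}. The idea is to read such a combination in the group ring of $A$, modulo a maximal ideal.

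\begin{prop}\label{prop:key}
Let $\ell$ be a prime and let $\mu\colon A\to\overline{\F}_\ell^\times$ be a homomorphism. Then there are a subgroup $H\le G$ and a linear constituent $\lambda$ of $\Res^G_H\chi$ such that $A_\lambda$ has order prime to $\ell$ and $A_\lambda\le\ker\mu$.
\end{prop}

\begin{proof}
For a virtual character $\xi$ of $G$ define
$$\Theta(\xi)=\sum_{a\in A}\langle\xi,\chi^a\rangle\,a\in\ZZ A .$$
The characters $\chi^a$ are irreducible and pairwise distinct, so $\Theta(\chi)=1$. If $\tau\in\Gamma$ has image $\bar\tau$ in $A$, then $\Theta(\xi^\tau)=\bar\tau\,\Theta(\xi)$.

Extend $\mu$ to a ring homomorphism $\ZZ A\to\overline{\F}_\ell$. Since $\mu(\Theta(\chi))=1$, Brauer's theorem yields a linear character $\lambda$ of a subgroup $H$ such that $\alpha=\Theta(\Ind_H^G\lambda)$ satisfies $\mu(\alpha)\ne0$.

The element $\alpha$ is fixed under multiplication by $A_\lambda$. It is therefore a multiple of $\sum_{a\in A_\lambda}a$ in $\ZZ A$, and so $\sum_{a\in A_\lambda}\mu(a)\ne0$. This forces $\mu$ to be trivial on $A_\lambda$, and $|A_\lambda|$ to be prime to $\ell$.

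Finally, $\alpha\ne0$ means that $\lambda$ is a constituent of $\Res^G_H\chi^a$ for some $a\in A$. We replace $\lambda$ by a Galois conjugate that is a constituent of $\Res^G_H\chi$. This does not change $o(\lambda)$, and hence does not change $A_\lambda$.
\end{proof}

\subsection{The conductor}
Let $n=c(\chi)$, which divides $|G|$. For a prime $p\mid n$, let $I_p$ be the image of $\Gal(\Q_n/\Q_{n/p})$ in $A$. Since $n$ is minimal, $I_p\ne1$. Choose $a_p\in I_p$ of prime order, and call this order $r(p)$.

\begin{lem}\label{lem:cond}
If $a_p\notin A_\lambda$, then $n_p$ divides $o(\lambda)$.
\end{lem}

\begin{proof}
Let $m=o(\lambda)$. The stabilizer of $\lambda$ in $\Gamma$ maps onto $\Gal(\Q_n/\Q_{\gcd(m,n)})$. If $n_p\nmid m$, then $\gcd(m,n)$ divides $n/p$, and so $I_p\le A_\lambda$.
\end{proof}

Call a prime $r$ \emph{crowded} if $r(p)=r$ for more than $r$ of the prime divisors $p$ of $n$.

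\begin{prop}\label{prop:crowded}
If at most one prime is crowded, then $\chi$ has an eigenvalue of order $n$.
\end{prop}

\begin{proof}
Choose a prime $\ell$ such that no prime $r\ne\ell$ is crowded. Let $r\ne\ell$, and let $X_r$ be the group of homomorphisms from the Sylow $r$-subgroup of $A$ to $\overline{\F}_\ell^\times$. For each $p$ with $r(p)=r$, the elements of $X_r$ that are trivial on $a_p$ form a subgroup of index $r$. There are at most $r$ such primes $p$, and all these subgroups contain the identity, so they do not cover $X_r$.

Taking a product over $r\ne\ell$, we obtain $\mu\colon A\to\overline{\F}_\ell^\times$ with $\mu(a_p)\ne1$ whenever $r(p)\ne\ell$. Let $\lambda$ be given by Proposition~\ref{prop:key}. If $r(p)=\ell$, then $a_p\notin A_\lambda$ because $\ell\nmid|A_\lambda|$. If $r(p)\ne\ell$, then $a_p\notin A_\lambda$ because $A_\lambda\le\ker\mu$. Thus $n$ divides $o(\lambda)$, by Lemma~\ref{lem:cond}.
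\end{proof}

We can now prove the last main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:feit}]
(i) Choose a prime $\ell$ such that the Hall $\ell'$-subgroup of $\Gal(E/\Q)$ is cyclic. Let $\mu$ be the inflation to $A$ of a homomorphism $\Gal(E/\Q)\to\overline{\F}_\ell^\times$ that is injective on this subgroup, and let $\lambda$ be given by Proposition~\ref{prop:key}. The image of $A_\lambda$ in $\Gal(E/\Q)$ is an $\ell'$-group on which $\mu$ is trivial, so this image is trivial. Thus $E\subseteq\Q_{o(\lambda)}$, and the conductor of $E$ divides $o(\lambda)$.

(ii) Two different crowded primes would require at least $3+4=7$ prime divisors of $n$. So Proposition~\ref{prop:crowded} applies.

(iii) Take $\ell=2$, and choose $\mu\colon A\to\overline{\F}_2^\times$ uniformly at random. If $r(p)$ is odd, then $\mu(a_p)\ne1$ with probability $1-1/r(p)\ge2/3$. Hence some $\mu$ satisfies $\mu(a_p)\ne1$ for at least two thirds of the primes $p$ with $r(p)$ odd. Let $\lambda$ be given by Proposition~\ref{prop:key} for this $\mu$. Then $a_p\notin A_\lambda$ for these primes, and also for all $p$ with $r(p)=2$. Now apply Lemma~\ref{lem:cond}.
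\end{proof}

\begin{rmk}\label{rmk:limit}
The argument requires a maximal ideal of $\ZZ A$ containing all the elements $\sum_{a\in I_p}a$ for $p\mid n$. Suppose that $A\cong C_2^2\times C_3^2$, that $n$ has seven prime divisors, and that the groups $I_p$ are the three subgroups of order $2$ and the four subgroups of order $3$. Then no such ideal exists. This is the first case of Feit's conjecture that the method leaves open.
\end{rmk}

\end{document}
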